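\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[T1]{fontenc}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\free}{\one_{\mathrm{free}}}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{A local lemma for fractional clique decompositions\\ of partite hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a divisible $r$-partite $k$-uniform hypergraph with $n$ vertices in each part has a fractional $K_r^k$-decomposition if, for every $1\le j<k$, any $j$ vertices lie in at most $(c_kn/r)^{k-j}$ non-edges on any $k$ parts. This is best possible up to the constant $c_k$. The missing codegree is allowed to have order $n/r$, whereas a condition on codegrees alone must require $n/r^{k-1-o(1)}$. The same theorem holds for non-partite hypergraphs. It follows from a local lemma with prescribed marginals: under a sparseness hypothesis, a random assignment can avoid all bad events while having exactly specified distributions on every $k$ variables.
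\end{abstract}

\section{Introduction}

Write $K_r^k$ for the complete $k$-uniform hypergraph ($k$-graph) on $r$ vertices. A \emph{fractional $K_r^k$-decomposition} of a $k$-graph $G$ assigns non-negative weights to the copies of $K_r^k$ in $G$ so that every edge receives total weight one. If all weights are $0$ or $1$, it is a \emph{$K_r^k$-decomposition}. Extremal design theory asks how many edges may be deleted from a complete host, and in what pattern, before such decompositions cease to exist.

For graphs the order of magnitude is known. Montgomery \cite{Mont19} showed that minimum degree $(1-\frac1{100r})n$ forces a fractional $K_r$-decomposition. Delcourt, Henderson, Lesgourgues and Postle \cite{DHLP} showed that for large $r$ the constant $\frac1{100}$ cannot be raised beyond $2\sqrt2-2$. For triangles, Delcourt and Postle \cite{DP} proved that the threshold is $3n/4$, as Nash-Williams had conjectured.

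For $k$-graphs, attention has centred on the minimum codegree. Glock, K\"uhn and Osthus \cite{GKO} conjectured that a missing codegree of $c_kn/r^{k-1}$ can be tolerated. In the fractional problem, Barber, K\"uhn, Lo, Montgomery and Osthus \cite{BKLMO} reached $c_kn/r^{2k-1}$, and Delcourt, Lesgourgues and Postle \cite{DLP} reached $c_{k,\ve}n/r^{k-1+\ve}$ for every $\ve>0$. The exponent $k-1$ cannot be lowered, since a missing codegree of order $n\log r/r^{k-1}$ can destroy every copy of $K_r^k$ \cite{LZ}.

The partite problem governs the completion of mutually orthogonal Latin squares and of orthogonal arrays, and much less is known about it. For $r$-partite graphs with parts of size $n$, Montgomery \cite{Mont17} allowed each vertex to miss $n/(10^6r^3)$ vertices in each other part. Longbrake, Simkin, Yepremyan and Zheng \cite{LSYZ} recently raised this to $n/(30r^2)$. For triangles the much better bound $0.231n$ is available \cite{ABLP}. For partite $k$-graphs, Keevash \cite{Kee} obtains decompositions when the missing codegree is an extremely small fraction of $n$. We know of no earlier bound that is polynomial in $r$ when $k\ge3$.

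We give a condition of the optimal order in every uniformity. It is also far weaker than a codegree condition. Let $G$ be an $r$-partite $k$-graph with parts $V_1,\dots,V_r$ of size $n$. For $T\subseteq[r]$, a \emph{tuple on $T$} is an element of $V_T=\prod_{i\in T}V_i$. A \emph{non-edge} is a tuple on a $k$-set that is not an edge. We call $G$ \emph{divisible} if, for every tuple $x$ on a $(k-1)$-set $U$, the number of $v\in V_i$ that extend $x$ to an edge is the same for all $i\notin U$. This is necessary for a fractional decomposition, because each of these numbers equals the total weight of the cliques containing $x$. Let $\Delta_j(\overline G)$ be the largest number of non-edges on one $k$-set $S$ that contain one given tuple on a $j$-subset of $S$.

\begin{theorem}\label{thm:main}
For every $k\ge2$ there is $c=c(k)>0$ such that the following holds for all $r>k$ and $n\ge1$. Every divisible $r$-partite $k$-graph $G$ with parts of size $n$ and
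\begin{equation}\label{eq:hyp}
\Delta_j(\overline G)\le\Big(\frac{cn}{r}\Big)^{k-j}\qquad\text{for all }1\le j\le k-1
\end{equation}
has a fractional $K_r^k$-decomposition.
\end{theorem}

Condition \eqref{eq:hyp} is of local lemma type. Up to the constant, it says that a random transversal through any given non-empty tuple contains few non-edges through that tuple in expectation. Equivalently, the non-edges have no larger degrees than a complete partite $k$-graph with parts of size $cn/r$. Deleting such a $k$-graph shows that the theorem is false for every $c>1$ (Proposition~\ref{prop:hole}).

If $\Delta_{k-1}(\overline G)\le(c/r)^{k-1}n$, then \eqref{eq:hyp} holds for every $j$. So Theorem~\ref{thm:main} contains the fractional partite form of the bound conjectured in \cite{GKO}. However, only the vertex degrees have to be that small. The missing codegree may be larger by a factor of order $r^{k-2}$. This is new for non-partite $k$-graphs too, where $\Delta_j(\overline G)$ denotes the largest number of non-edges containing a $j$-set.

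\begin{corollary}\label{cor:nonpartite}
For every $k\ge2$ there is $c>0$ such that, for $r>k$ and $n\ge n_0(k,r)$, every $n$-vertex $k$-graph satisfying \eqref{eq:hyp} has a fractional $K_r^k$-decomposition.
\end{corollary}

A \emph{partial orthogonal array} of strength $k$ and order $n$ is a set of rows in $[n]^r$, no two of which agree in $k$ columns. It is complete if it has $n^k$ rows. The case $k=2$ corresponds to $r-2$ mutually orthogonal partial Latin squares.

\begin{corollary}\label{cor:OA}
For every $k\ge2$ there is $c>0$ such that the following holds for fixed $r>k$ and $n\to\infty$. Suppose that in a partial orthogonal array of strength $k$ with $r$ columns, at most $(cn/r)^{k-j}$ rows have given entries in $j$ given columns, for all $1\le j<k$. Then the array extends to one with $(1-o(1))n^k$ rows. If $k=2$, it extends to a complete one.
\end{corollary}

For $k=2$, Theorem~\ref{thm:main} replaces the order $r^{-2}$ in \cite{LSYZ} by the correct order $r^{-1}$. We make no attempt to optimize $c(k)$, and for small $r$ the bound of \cite{LSYZ} is better than ours. Two problems remain open here: we do not determine the best constant, even for graphs, and for $k\ge3$ we obtain fractional and approximate decompositions but not exact ones.

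\subsection{Organization}

Section~\ref{sec:sketch} outlines the argument. Section~\ref{sec:setup} states the general result, Theorem~\ref{thm:LLL}, and proves two preliminary lemmas. Section~\ref{sec:one} samples a random box of cliques. Section~\ref{sec:two} adjusts the choice of a clique inside the box and bounds the resulting correlations. Section~\ref{sec:proof} deduces all the results above.

\section{Proof sketch}\label{sec:sketch}

A fractional decomposition of $G$ is, after normalization, a random clique whose restriction to any $k$ parts is a uniformly random edge. We construct such a random clique in two phases.

In Phase 1 we go through the parts in order and choose two vertices in each by rejection sampling. The result is a \emph{box}, all of whose $2^r$ transversals are cliques. In Phase 2 we choose one transversal by a vector $b\in\{0,1\}^r$. Prescribing the parity of $\sum_{i\in T}b_i$ changes the distribution on $T$ by a signed octahedron, and it leaves every proper subset of $T$ unaffected. So we can correct single parts first, then pairs, and so on up to $k$-sets. Each set is corrected once and exactly.

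Parity conditions on disjoint sets can be imposed at the same time. It is therefore enough that the corrections meeting any one part are small. We never need the sum of all corrections on a clique to be small, and this is the source of the gain over adding up the corrections linearly.

It remains to bound the errors to be corrected. Once all proper subsets of $T$ are correct, the error on $T$ is a difference of joint cumulants. We express a cumulant of order $m$ through $m$ independent copies of the whole experiment. Rotating the copies on a union of components of an auxiliary hypergraph shows that the cumulant is controlled by the probability that $T$ lies in a single component. Under \eqref{eq:hyp} this hypergraph is subcritical, and counting paths gives the required bound.

Several ingredients have precedents. Signed octahedra go back to Graver and Jurkat \cite{GJ} and Wilson \cite{Wil}. For $k=2$ they underlie the edge-adjusters of \cite{LSYZ}, where vertices are also corrected before edges. Alon, Goldreich and Mansour \cite{AGM} repair almost $k$-wise independent distributions by mixing in parity constraints one at a time. The root-of-unity formula for cumulants is classical (see \cite{Good}), and cyclic symmetry of replicas is used to bound cumulants in statistical mechanics \cite{JM}. The closest analogues of Theorem~\ref{thm:LLL} that we know are the low-density realizability theorems for point processes, such as \cite{KLS}.

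\section{Setup}\label{sec:setup}

Fix $r\ge k\ge2$ and disjoint sets $V_1,\dots,V_r$ of size $n$. We refer to both $i$ and $V_i$ as a \emph{part}. The letter $C$ denotes positive constants that depend only on $k$ and may change from line to line. Subsets of $[r]$ called $B,T,U,W$ have at most $k$ elements.

For $f\colon V_T\to\R$ and $U\subseteq T$, let $\E[f\mid x_U]$ be the average of $f$ over the tuples on $T$ that extend $x_U\in V_U$. Put
\[
\|f\|=\max_{\emptyset\ne U\subseteq T}\ \max_{x_U\in V_U}\ r^{|T\setminus U|}\,\E\big[\,|f|\ \big|\ x_U\big].
\]
Let $\|f\|_\circ$ be the same maximum with $U=T$ excluded. Note that $|f|\le\|f\|$ pointwise.

\subsection{A local lemma with prescribed marginals}

\begin{definition}
A \emph{system of order $t$} is a family of functions $\rho_T\colon V_T\to\R_{\ge0}$, for $|T|\le t$, such that $\rho_\emptyset=1$ and $\E[\rho_T\mid x_U]=\rho_U(x_U)$ whenever $U\subseteq T$. A random $y\in V_{[r]}$ \emph{has marginals $\rho$} if $\PP(y_T=x)=n^{-|T|}\rho_T(x)$ for all $|T|\le t$ and $x\in V_T$. The \emph{cumulants} of $\rho$ are $\kappa_{\{i\}}(\rho)=\rho_{\{i\}}-1$ and
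\[
\kappa_T(\rho)(x)=\sum_{\pi}(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}\rho_B(x_B)\qquad(|T|\ge2),
\]
where $\pi$ runs over the partitions of $T$.
\end{definition}

Thus $\kappa_T(\rho)$ equals $\rho_T$ plus a polynomial in the $\rho_U$ with $U\subsetneq T$. It vanishes wherever all $\rho_U$ with $U\subseteq T$ equal one.

Suppose that some tuples, on sets of sizes between $2$ and $k$, are declared to be \emph{conflicts}. Let $h_T$ be the indicator function of the conflicts on $T$. A tuple is \emph{free} if it contains no conflict, and $\free$ is the indicator function of the free tuples.

\begin{theorem}\label{thm:LLL}
For every $k\ge2$ there is $\eta>0$ such that the following holds for all $1\le t\le k\le r$ and all $n$. Suppose that
\begin{equation}\label{eq:sparse}
\|h_T\|_\circ\le\eta\qquad\text{for all }2\le|T|\le k.
\end{equation}
Let $\rho$ be a system of order $t$ that vanishes on tuples that are not free, and suppose that $\|\kappa_T(\rho)\free\|\le\eta$ for all $1\le|T|\le t$. Then there is a random free $y\in V_{[r]}$ with marginals $\rho$.
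\end{theorem}

The Lov\'asz local lemma \cite{EL} gives one free $y$ under \eqref{eq:sparse}. Theorem~\ref{thm:LLL} lets us prescribe its marginals as well. For example, take $\rho\equiv1$ and $t=k-1$. Then every $r$-partite $k$-graph satisfying \eqref{eq:hyp}, divisible or not, has a random clique whose vertices are uniform and $(k-1)$-wise independent.

We next check the hypotheses for decompositions. Let $G$ be a divisible $r$-partite $k$-graph. For a tuple $x_U$ and a $k$-set $S\supseteq U$, let $d(x_U)$ be the proportion of non-edges among the tuples on $S$ that extend $x_U$. By divisibility, this does not change when we exchange one element of $S\setminus U$ for another part. Hence it does not depend on $S$.

\begin{lemma}\label{lem:reduction}
Let $\ve\le1/4$. Suppose that every vertex lies in an edge, and that $d(x_U)\le\ve r^{-(k-|U|)}$ whenever $1\le|U|<k$ and $x_U$ lies in an edge. Let the conflicts be the minimal tuples of size at most $k$ that lie in no edge, and let $\rho_T(x)=(1-d(x))/(1-d(\emptyset))$. Then the hypotheses of Theorem~\ref{thm:LLL} hold with $t=k$ and with $C\ve$ in place of $\eta$.
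\end{lemma}

\begin{proof}
A tuple of size at most $k$ is free exactly when it lies in an edge. So $\rho$ is a system that vanishes on the other tuples. Fix $\emptyset\ne U\subseteq T$ and $x_U$. If $x_U$ is not free, then it extends to no free tuple, and it extends to no larger conflict by minimality. So assume that $x_U$ is free. If $U\neq T$, then $\E[h_T\mid x_U]\le d(x_U)\le\ve r^{-|T\setminus U|}$.

We have $d(\emptyset)\le\ve r^{-(k-1)}$, so all values of $\rho$ lie in $[0,2]$. Therefore
\[
|\kappa_T(\rho)(x)|\le C\sum_{W\subseteq T}|\rho_W(x_W)-1|\le C\sum_{W\subseteq T}d(x_W).
\]
The average of $d(x_W)$ given $x_U$ is $d(x_{W\cap U})$. This is at most $\ve r^{-(k-|U|)}\le \ve r^{-|T\setminus U|}$.
\end{proof}

From now until the end of Section~\ref{sec:two} we assume \eqref{eq:sparse}, with $\eta$ sufficiently small in terms of $k$.

\subsection{Boxes}

A \emph{box} on a set of parts consists of an ordered pair $z_i=(z_i^0,z_i^1)\in V_i^2$ for each of these parts. Its \emph{corners} are the tuples $z^b=(z_i^{b_i})_i$, where $b$ is a $0/1$ vector. A box is \emph{free} if all its corners are free. For a function $\phi$ of boxes on $T$, define $\|\phi\|$ as above with $V_i^2$ in place of $V_i$. With $z$ a uniformly random box on $T$, put
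\[
\partial\phi(y)=2^{-|T|}\sum_{b\in\{0,1\}^T}(-1)^{|b|}\,\E\big[\phi(z)\ \big|\ z^b=y\big]\qquad(y\in V_T).
\]
We say that $g\colon V_T\to\R$ has \emph{zero marginals} if its average over any one coordinate vanishes. Every $\partial\phi$ has zero marginals, because on averaging over $y_i$ the terms whose vectors $b$ differ only at $i$ cancel. If $\phi$ is supported on free boxes, then $\partial\phi$ is supported on free tuples. The converse holds with a good bound.

\begin{lemma}\label{lem:fill}
If $g\colon V_T\to\R$ has zero marginals and is supported on free tuples, then $g=\partial\phi$ for some $\phi$ that is supported on free boxes and satisfies $\|\phi\|\le2^{k+1}\|g\|$.
\end{lemma}

\begin{proof}
Let $\phi_0(z)=2^{|T|}g(z^{\mathbf 0})\one\{z\text{ free}\}$, so that $\|\phi_0\|\le2^k\|g\|$. The function $g'=g-\partial\phi_0$ has zero marginals and is supported on free tuples. It suffices to show that $\|g'\|\le\|g\|/2$, since we can then repeat the construction with $g'$ and sum a geometric series.

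As $g$ has zero marginals, $\E[g(z^{\mathbf 0})\mid z^b=y]$ equals $g(y)$ for $b=\mathbf 0$ and vanishes otherwise. Hence
\[
g'(y)=\sum_b(-1)^{|b|}\,\E\big[g(z^{\mathbf 0})\one\{z\text{ not free}\}\ \big|\ z^b=y\big].
\]
Fix $\emptyset\ne U\subseteq T$ and $y_U$, which we may assume to be free. Then $\E[|g'|\mid y_U]$ is at most a sum of $C$ terms
\[
\E\big[\,|g(z^{\mathbf 0})|\,h_W(z_W^e)\ \big|\ z_U^b=y_U\big],\qquad W\subseteq T,\quad e\in\{0,1\}^W,\quad b\in\{0,1\}^T.
\]
Call the vertices of $z_U^b$ \emph{pinned}. A term vanishes if $e=\mathbf 0$ or if all vertices of $z^e_W$ are pinned. Two cases remain.

Suppose that $z_W^e$ contains an unpinned vertex $z_i^1$. Averaging over this vertex gives a factor at most $\eta/r$. Averaging $|g|$ over $z^{\mathbf 0}_{T\setminus U}$ then gives at most $\|g\|r^{-|T\setminus U|}$.

Otherwise, let $F\subseteq W$ index the unpinned vertices of $z_W^e$. Then $e$ vanishes on $F$, and $\emptyset\ne F\ne W$. The vertices $z_i^0$ with $i\in T\setminus(U\cup F)$ do not occur in $z_W^e$, and averaging $|g|$ over them gives at most $\|g\|r^{-|T\setminus(U\cup F)|}$. Averaging $h_W$ over $z_F^{\mathbf 0}$ then gives at most $\eta r^{-|F|}$.

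In both cases the term is at most $\eta\|g\|r^{-|T\setminus U|}$. So $\|g'\|\le C\eta\|g\|\le\|g\|/2$.
\end{proof}

\section{Phase 1: Sampling a box}\label{sec:one}

Put $\Lambda=\lceil4k\log_2r\rceil+5$. For every part $i$ and every \emph{level} $\ell\in[\Lambda]$, place an independent uniformly random pair from $V_i^2$ in the \emph{slot} $(i,\ell)$. For $i=1,\dots,r$ in turn, let $z_i$ be the first pair in part $i$ neither of whose vertices forms a conflict with vertices from $z_1,\dots,z_{i-1}$. If there is no such pair, let $z_i$ be the pair at level $\Lambda$ and say that Phase 1 \emph{fails}. If Phase 1 does not fail, then $z$ is a free box on $[r]$.

\subsection{Exploring several copies at once}

Fix $1\le m\le k$ and take $m$ independent copies of all the pairs. Each slot now holds $m$ pairs, and so it has $2m$ \emph{entries}. A \emph{position} is a slot together with the index of one of its entries.

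We define open slots part by part. A slot in part $i$ is \emph{dirty} if one of its entries forms a conflict with entries of open slots in earlier parts. The slot $(i,1)$ is \emph{open}, and $(i,\ell+1)$ is open if $(i,\ell)$ is open and dirty. These notions do not change when the copies are permuted within a slot. By induction on $i$, in each copy Phase 1 finds $z_i$ in an open slot.

Let
\[
Y_i=\sum_{T:\ \max T=i}\ \sum_{p}\ \E\big[h_T\ \big|\ x_{T\setminus\{i\}}=\text{the entries at }p\big],
\]
where $p$ runs over all choices of a position in an open slot in each part of $T\setminus\{i\}$. Then $Y_i$ is determined by the earlier parts. Given these, each slot in part $i$ is dirty with probability at most $2mY_i$. Call part $i$ \emph{light} if $2mY_i\le\sqrt\eta$. Let $\cG$ be the event that every part is light and has an open slot that is not dirty. On $\cG$, Phase 1 does not fail in any copy.

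\begin{lemma}\label{lem:dom}
Let $\cS'\subseteq\cS$ be sets of slots. Let $\ell_i$ be the highest level of a slot of $\cS'$ in part $i$, with $\ell_i=0$ if there is none. Conditionally on any values of the entries in $\cS$, the probability that every slot of $\cS'$ is open and lies in a light part is at most $4^{|\cS|}\prod_i4^{-\ell_i}$.
\end{lemma}

\begin{proof}
Let $\cS$ have $s_i$ slots in part $i$. At least $\ell_i-s_i$ slots below level $\ell_i$ in part $i$ lie outside $\cS$, and all of them must be dirty. Reveal the slots outside $\cS$ part by part. In a light part, each is dirty with conditional probability at most $\sqrt\eta\le1/4$.
\end{proof}

\subsection{The exploration rarely goes wrong}

\begin{lemma}\label{lem:good}
Condition on any values of the entries in at most $k$ slots, no two in the same part. Then $\PP(\cG^c)\le\eta r^{1-4k}$.
\end{lemma}

\begin{proof}
Let $\mathcal L_i$ be the event that all parts before $i$ are light. We claim that
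\begin{equation}\label{eq:moment}
\E\big[Y_i^\Lambda\one_{\mathcal L_i}\big]\le(C\eta)^\Lambda.
\end{equation}
Expand $Y_i^\Lambda$ as a sum over sequences of $\Lambda$ terms $(T,p)$, each with the requirement that the slots of $p$ are open. In a given term, call a part of $T\setminus\{i\}$ \emph{old} if it contains a conditioned slot or occurs in an earlier term, and \emph{new} otherwise.

Apply Lemma~\ref{lem:dom}, with $\cS'$ the set of slots in the sequence and $\cS$ obtained by adding the conditioned slots. This replaces $\one_{\mathcal L_i}$ and the openness requirements by a factor $4^{k+k\Lambda}\le C^\Lambda$, together with a factor $4^{-\ell}$ for each position at level $\ell$ in a new part.

Now average over the entries in new parts, from the last term to the first. Consider a term with $j$ old and $j'$ new parts. By \eqref{eq:sparse}, it contributes at most $\eta r^{-j'-1}$ if $j\ge1$, and at most $\eta r^{-j'}$ if $j=0$. Its new parts can be chosen in at most $r^{j'}$ ways, and the factors $4^{-\ell}$ sum to at most $C$ over the positions in them. Its old parts and their positions can be chosen in at most $(C\Lambda^2)^j$ ways. Summing over one term therefore gives at most $C\eta(1+\Lambda^{2k}/r)\le C\eta$. This proves \eqref{eq:moment}.

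By Markov's inequality, $i$ is the first part that is not light with probability at most $(C\sqrt\eta)^\Lambda$. The probability that part $i$ is light and all its slots are dirty is at most $(\sqrt\eta)^{\Lambda-1}$. For small $\eta$, both bounds are at most $\eta^{\Lambda/4}\le\eta2^{4-\Lambda}\le\eta r^{-4k}/2$. Summing over $i$ finishes the proof.
\end{proof}

We will use this in the following form. There are at most $(2k\Lambda)^k$ ways to choose one position in each of at most $k$ given parts, and since $\Lambda\le Cr$,
\begin{equation}\label{eq:negligible}
(2k\Lambda)^k\cdot\eta r^{1-4k}\le C\eta r^{-k}.
\end{equation}

\section{Phase 2: Parity adjustment}\label{sec:two}

\subsection{Choosing a corner}

Fix a linear order on the non-empty subsets of $[r]$ of size at most $k$ in which smaller sets come first. For each such $T$, let $\theta_T$ be a function from the boxes on $T$ to $[-1,1]$. These functions will be chosen in Section~\ref{sec:proof}.

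Take independent uniform \emph{coins} $u_T\in[0,1]$ and \emph{bits} $\beta_i\in\{0,1\}$. Call $T$ \emph{active} if $u_T<|\theta_T(z_T)|$. Call it \emph{kept} if it is active and meets no earlier active set. Kept sets are pairwise disjoint. Obtain $b$ from $\beta$ by resetting, for each kept $T$, the bit at $\max T$ so that
\[
(-1)^{\sum_{i\in T}b_i}=\operatorname{sgn}\theta_T(z_T).
\]
The output is the corner $y=z^b$.

Let $\PP^*$ denote probability conditional on Phase 1 not failing, and let $\rho^\theta$ be the marginals of $y$ under $\PP^*$. Under $\PP^*$ the output is always free. For a box $w$ on $B$, put
\[
a_B(w)=n^{2|B|}\,\PP^*\big(z_B=w\text{ and no active set before $B$ meets $B$}\big).
\]
This depends only on those $\theta_T$ with $T$ before $B$.

\begin{lemma}\label{lem:response}
Let $\theta'$ be obtained from $\theta$ by setting $\theta_T=0$ for all $|T|\ge|B|$. Then $\rho^\theta_U=\rho^{\theta'}_U$ for all $U\subsetneq B$, and
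\[
\rho^\theta_B=\rho_B^{\theta'}+\partial(a_B\theta_B).
\]
\end{lemma}

\begin{proof}
Since kept sets are disjoint, given $z$ and the coins, the vector $b_U$ has density
\[
\prod_{T\subseteq U,\ T\text{ kept}}\Big(1+\operatorname{sgn}\theta_T(z_T)\,(-1)^{\sum_{i\in T}b_i}\Big)
\]
with respect to the uniform distribution on $\{0,1\}^U$. Whether a set of size less than $|B|$ is kept is the same for $\theta$ and $\theta'$. This gives the first claim. It also shows that the two densities for $U=B$ agree unless $B$ is kept. If $B$ is kept, then no proper subset of $B$ is, so the densities differ by $\operatorname{sgn}\theta_B(z_B)(-1)^{|b_B|}$. Finally, the probability that $z_B=w$ and $B$ is kept is $n^{-2|B|}a_B(w)|\theta_B(w)|$. Summing over $w$ gives the second claim.
\end{proof}

For the rest of this section, suppose that $\|\theta_T\|\le\tau$ for all $T$, where $\tau\ge\eta$ and $\tau$ is sufficiently small in terms of $k$.

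\subsection{Links}

Take $m\le k$ independent copies of the pairs, coins and bits, and run the exploration of Section~\ref{sec:one}. Call a set $T$ a \emph{link} if at least one of the following holds.
\begin{enumerate}[(L1)]
\item Some entries of open slots, one in each part of $T$, form a conflict.
\item One of the $m$ copies of $u_T$ is less than $|\theta_T(w)|$, for some box $w$ on $T$ each of whose pairs is one of the $m$ pairs in an open slot.
\end{enumerate}
A \emph{certificate} for $T$ specifies the positions in (L1), or the copy of the coin and the locations of the pairs in (L2). It uses one slot in each part of $T$, and there are at most $C$ certificates using given slots. It is \emph{valid} if the conflict or inequality in question occurs, whether or not its slots are open. By a \emph{component} we mean a component of the hypergraph on $[r]$ formed by the links.

\begin{lemma}\label{lem:links}
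Let $\emptyset\ne U\subseteq B$, and fix a \emph{root} slot $(a,\ell_a)$ for every $a\in B$. Condition on the values of some entries of the roots in the parts of $U$, and suppose that these values contain no conflict. Let $\cA$ be the event that all roots are open, some link meets $B$, and every element of $B$ is in the same component as an element of $U$. Then
\[
\PP(\cA\cap\cG)\le C\tau\,r^{-|B\setminus U|}\prod_{a\in B}4^{-\ell_a/2k}.
\]
\end{lemma}

\begin{proof}
On $\cA$ we select a sequence of links $T_1,\dots,T_L$ with $L\ge1$. A part of $T_s$ is \emph{old} if it lies in $U\cup T_1\cup\dots\cup T_{s-1}$, and \emph{new} otherwise.

If $U=B$, we take a single link that meets $B$. If $U\ne B$, we start with only $U$ covered. While some element of $B$ is uncovered, we append a shortest chain of links from the covered set to such an element, and regard all parts in the chain as covered. Then:
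\begin{itemize}
\item there are at most $k-1$ chains, and every link has an old part and a new part;
\item unless $T_s$ starts a chain, its old parts lie in $T_{s-1}$;
\item every part lies in at most two links of each chain.
\end{itemize}
Choose a valid certificate with open slots for each selected link. We take a union bound over all such certified sequences.

Fix a sequence with its certificates. Count one \emph{use} of a slot for each certificate that involves it, and one more if it is a root. Each part has at most $2k$ uses. By Lemma~\ref{lem:dom}, given the coins and the entries of the used slots, the probability that these slots are open and $\cG$ holds is at most
\[
\prod_{\text{uses}}4^{1-\ell/2k},
\]
where $\ell$ is the level of the slot used. The roots contribute at most $C\prod_a4^{-\ell_a/2k}$ to this product. The remaining factors sum to at most $C^L$ over all choices of certificates for given sets $T_1,\dots,T_L$.

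Next we bound the probability that all the certificates are valid. The sets $T_s$ are distinct, so their coins are independent. Average over the coins, and then over the slots in the new parts of $T_L,T_{L-1},\dots,T_1$ in this order. None of these slots is conditioned. By \eqref{eq:sparse} and $\|\theta_T\|\le\tau$, a link with $j\ge1$ new parts contributes at most $\tau r^{-j}$.

A link without new parts occurs only when $U=B$, and it contributes at most $\tau$. For (L2) this is because $|\theta_T|\le\tau$. For (L1), the conditioned entries contain no conflict, so a valid certificate involves an unconditioned entry, and averaging over that entry gives at most $\eta/r$. In all cases, a sequence with $N$ new parts in total is valid with probability at most $\tau^Lr^{-N}$.

Finally we count the sequences of sets with given $L$ and $N$. The numbers of new parts in the links can be chosen in $C^L$ ways. All elements of $B\setminus U$ occur as new parts, and their places can be chosen in at most $(kL)^k$ ways. The other new parts can be chosen in at most $r^{N-|B\setminus U|}$ ways. The links that start chains, together with their old parts, can be chosen in at most $(CL)^{C}$ ways. The old parts of each other link can be chosen in at most $2^k$ ways. So there are at most $C^Lr^{N-|B\setminus U|}$ sequences. Since $N\le kL$, we obtain
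\[
\PP(\cA\cap\cG)\le \sum_{L\ge1}(C\tau)^L\,r^{-|B\setminus U|}\prod_{a\in B}4^{-\ell_a/2k},
\]
and the lemma follows as $\tau$ is small.
\end{proof}

\subsection{Bounding cumulants}

Let $\tilde\rho$ be the marginals of $y$ \emph{without} conditioning on the success of Phase 1.

\begin{lemma}\label{lem:rotate}
Let $x\in V_B$ and take $m=|B|$ copies. Let $\cE_x$ be the event that every $x_a$ is an entry of an open slot, some link meets $B$, and $B$ lies in one component. Then
\[
|\kappa_B(\tilde\rho)(x)|\le m^mn^m\,\PP(\cE_x).
\]
\end{lemma}

\begin{proof}
Suppose first that $B=\{a\}$. Let $y_a'$ be the entry of slot $(a,1)$ selected by $\beta_a$. It is uniformly distributed, and it equals $y_a$ if no link meets $a$. Hence $|\PP(y_a=x_a)-1/n|\le\PP(\cE_x)$, as required.

Now let $m\ge2$ and index the copies by $\mathbb Z_m$. Let $y^{(c)}$ be the output of copy $c$, let $\zeta=e^{2\pi\mathrm i/m}$, and put
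\[
X_a^{(c)}=n\one\{y_a^{(c)}=x_a\},\qquad Z_a=\sum_{c\in\mathbb Z_m}\zeta^cX_a^{(c)}\qquad(a\in B).
\]
The joint cumulant of $(X_a^{(0)})_{a\in B}$ is $\kappa_B(\tilde\rho)(x)$. Joint cumulants are multilinear, and additive over independent summands. So the joint cumulant of any $j$ of the $Z_a$ is $\sum_c\zeta^{cj}$ times that of the corresponding $X_a^{(0)}$. This vanishes for $1\le j<m$. By the formula expressing moments through cumulants,
\begin{equation}\label{eq:replica}
\E\prod_{a\in B}Z_a=m\,\kappa_B(\tilde\rho)(x).
\end{equation}

Fix $D\subseteq[r]$ with $0<|B\cap D|<m$, and let $\mathcal F_D$ be the event that $D$ is the component of $\min B$. Rotate the copy index by one for all pairs and bits in the parts of $D$, and for all coins $u_T$ with $T\subseteq D$. This map preserves the probability measure. It does not change the open slots or the links, so it preserves $\mathcal F_D$.

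In any copy, every conflict met in Phase 1 and every active set is a link. So on $\mathcal F_D$, the output of a copy on $D$ is the result of running both phases on $D$ alone, and likewise for $[r]\setminus D$. Hence the rotation multiplies $Z_a$ by a fixed primitive $m$-th root of unity for $a\in B\cap D$, and leaves the other $Z_a$ unchanged. As $0<|B\cap D|<m$, it multiplies $\prod_aZ_a$ by a constant different from one. Therefore $\E[\one_{\mathcal F_D}\prod_aZ_a]=0$.

So in \eqref{eq:replica} we may restrict to the event that $B$ lies in one component, and then some link meets $B$. We have $|Z_a|\le mn$, and $Z_a=0$ unless $x_a$ is an entry of an open slot. The bound follows.
\end{proof}

\begin{proposition}\label{prop:estimates}
There are $\tau_*\in(0,1)$ and $C_*$, depending only on $k$, such that the following holds. If $\eta\le\tau\le\tau_*$ and $\|\theta_T\|\le\tau$ for all $T$, then for every non-empty $B$,
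\begin{enumerate}[(i)]
\item $\|\kappa_B(\rho^\theta)\free\|\le C_*\tau$, and
\item $a_B(w)\ge1/2$ for every free box $w$ on $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Fix $\emptyset\ne U\subseteq B$ and a free tuple $x_U$, and take $m=|B|$ copies. Let $p$ range over the choices of one position in each part of $B$. Let $\cA_p$ be the event of Lemma~\ref{lem:links} whose roots are the slots of $p$. Then
\[
n^m\,\PP(\cE_x)\le\sum_p\PP(\cA_p\mid\text{the entries at $p$ are }x).
\]
Averaging over $x_{B\setminus U}$ removes the conditioning in the parts of $B\setminus U$. We split each $\cA_p$ according to whether $\cG$ holds. Lemmas~\ref{lem:rotate}, \ref{lem:links} and~\ref{lem:good}, with \eqref{eq:negligible}, give
\[
\E\big[\,|\kappa_B(\tilde\rho)|\ \big|\ x_U\big]\le C\tau r^{-|B\setminus U|}+C\eta r^{-k}.
\]
Thus $\|\kappa_B(\tilde\rho)\free\|\le C\tau$.

It remains to compare $\tilde\rho$ with $\rho^\theta$, for which we use one copy. For $x\in V_T$, sum as above over the positions from which $y_T=x$ could be taken. Lemmas~\ref{lem:dom} and~\ref{lem:good} and \eqref{eq:negligible} give
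\[
\tilde\rho_T(x)\le C\qquad\text{and}\qquad n^{|T|}\,\PP(y_T=x\text{ and Phase 1 fails})\le C\eta r^{-k}.
\]
Also, Phase 1 fails with probability at most $\eta r^{-k}$. Hence $|\rho_T^\theta-\tilde\rho_T|\le C\eta r^{-k}$ pointwise. The cumulants are fixed polynomials in these bounded quantities, so they too differ by at most $C\eta r^{-k}$ pointwise. This proves (i).

(ii) Take one copy, and condition on the slot $(a,1)$ holding $w_a$ for every $a\in B$. This event has probability $n^{-2|B|}$. By Lemma~\ref{lem:good} and Lemma~\ref{lem:links} with $U=B$, with conditional probability at least $1-\eta-C\tau\ge1/2$ the event $\cG$ holds and no link meets $B$. In that case Phase 1 does not fail, $z_B=w$, and no active set meets $B$. Passing from $\PP$ to $\PP^*$ only increases the probability of this outcome.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:LLL}]
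Put $\tau_0=\eta$ and $\tau_m=2^{k+2}(C_*+1)\tau_{m-1}$. Choose $\eta$ small enough for the lemmas above, and so that $\tau_k\le\tau_*$. Start with all $\theta_T=0$. We go through the sets $B$ with $1\le|B|\le t$ in the fixed order, and define $\theta_B$ so that
\[
\|\theta_B\|\le\tau_{|B|}\qquad\text{and}\qquad\rho_B^\theta=\rho_B.
\]
By Lemma~\ref{lem:response}, later choices do not alter $\rho_B^\theta$.

Let $|B|=m$, suppose that all earlier sets have been treated, and let $\theta'$ be as in Lemma~\ref{lem:response}. Put $g=\rho_B-\rho_B^{\theta'}$. The systems $\rho$ and $\rho^{\theta'}$ agree on every proper subset of $B$. Consequently $g$ has zero marginals, and
\[
g=\kappa_B(\rho)-\kappa_B(\rho^{\theta'}).
\]
Both systems vanish on tuples that are not free, so $g$ does as well. All functions in $\theta'$ have norm at most $\tau_{m-1}$. The hypothesis on $\rho$ and Proposition~\ref{prop:estimates}(i) therefore give
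\[
\|g\|\le\eta+C_*\tau_{m-1}\le(C_*+1)\tau_{m-1}.
\]
By Lemma~\ref{lem:fill}, $g=\partial\phi$ for some $\phi$ supported on free boxes with $\|\phi\|\le\tau_m/2$. By Proposition~\ref{prop:estimates}(ii), applied to the functions chosen so far, $a_B\ge1/2$ on free boxes. Define $\theta_B=\phi/a_B$ on free boxes and $\theta_B=0$ elsewhere. Then $\|\theta_B\|\le\tau_m<1$, and Lemma~\ref{lem:response} gives $\rho_B^\theta=\rho_B^{\theta'}+g=\rho_B$.

When all sets have been treated, the output $y$ under $\PP^*$ is free and has marginals $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $c\le1/4$, condition \eqref{eq:hyp} gives $d(x_U)\le cr^{-(k-|U|)}$ for all tuples with $1\le|U|<k$. In particular every vertex lies in an edge. For small $c$, Lemma~\ref{lem:reduction} and Theorem~\ref{thm:LLL} give a random clique $y$ such that $y_S$ is a uniformly random edge on $S$ for every $k$-set $S$. By divisibility, every $S$ carries the same number $M$ of edges. Giving each clique $K$ the weight $M\,\PP(y=K)$ yields a fractional decomposition.
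\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonpartite}]
We use the lift from \cite{Mont17}. Take $r$ disjoint copies of $V(G)$ as parts. Declare a tuple on a $k$-set to be an edge if its vertices project onto an edge of $G$. This $r$-partite $k$-graph is divisible. A tuple that lies in an edge has distinct projections. If it has size $j$ with $1\le j<k$, and $n\ge k^2r^k/c$, then
\[
d(x_U)\le(k-j)!\,(c/r)^{k-j}+k^2/n\le2\,k!\,c\,r^{-(k-j)}.
\]
For small $c$, every vertex lies in an edge, and Lemma~\ref{lem:reduction} and Theorem~\ref{thm:LLL} apply. The resulting random clique projects to a random copy of $K_r^k$ in $G$ that contains all edges of $G$ with the same positive probability. Rescaling gives a fractional decomposition.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:OA}]
Let $G$ consist of the tuples on $k$-sets of columns that occur in no row. Then $G$ is divisible and satisfies \eqref{eq:hyp}, so it has a fractional $K_r^k$-decomposition. R\"odl, Schacht, Siggers and Tokushige \cite{RSST} proved that the fractional and integer packing numbers of a fixed $k$-graph in an $N$-vertex $k$-graph differ by $o(N^k)$. So all but $o(n^k)$ edges of $G$ can be covered by edge-disjoint cliques, which we add as rows.

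For $k=2$, Barber, K\"uhn, Lo, Osthus and Taylor \cite[Corollary~1.6]{BKLOT} proved that the asymptotic partite minimum degree thresholds for fractional and exact $K_r$-decompositions of divisible $r$-partite graphs coincide. After halving $c$, the graph $G$ therefore has a $K_r$-decomposition when $n$ is large.
\end{proof}

We finish with the standard counting obstruction, which shows that \eqref{eq:hyp} is optimal up to the constant.

\begin{proposition}\label{prop:hole}
Let $n/(r-k+1)<s<n$. There is a divisible $r$-partite $k$-graph $G$ with parts of size $n$ that has $\Delta_j(\overline G)=s^{k-j}$ for all $1\le j<k$ and has no fractional $K_r^k$-decomposition.
\end{proposition}

\begin{proof}
Choose $A_i\subseteq V_i$ of size $s$, and let the non-edges be the tuples on $k$-sets that lie inside $\bigcup_iA_i$. Then $G$ is divisible and has the stated degrees. Suppose that it has a fractional decomposition, and fix a tuple $x\in A_1\times\dots\times A_{k-2}$, which is empty if $k=2$. The cliques containing $x$ have total weight $n^2-s^2$. For each of the $(r-k+2)s$ vertices $v\in A_{k-1}\cup\dots\cup A_r$, those that also contain $v$ have total weight $n-s$. No clique contains $x$ and two such vertices. Hence $(r-k+2)s(n-s)\le n^2-s^2$, that is, $(r-k+1)s\le n$. This is a contradiction.
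\end{proof}

\end{document}
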